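\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\IND}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\si}{\sigma}

\title{Approximate tensorization of entropy up to the Ising critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We measure the dependence among $N$ random variables by a matrix $J$ of mixed second differences of their log-density. The single spin spaces are arbitrary and many-body interactions are allowed. We prove that approximate tensorization of entropy holds uniformly over all measures with given coefficients $J$ if and only if the zero-field Ising ferromagnet with couplings $J$ has bounded relaxation time. This replaces the weak dependence condition of Caputo, Menz and Tetali by a necessary and sufficient one. On $\bbZ^d$ the threshold is the Ising critical point. For pair interactions, the worst constant is exactly the worst constant of the Ising ferromagnet in an external field. We also find the optimal constant in the approximate subadditivity of entropy.
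\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega=\Omega_1\times\cdots\times\Omega_N$ be a product of $N\ge2$ measurable spaces. We study probability measures of the form
\begin{equation}\label{gibbs}
\mu(dx)=Z^{-1}e^{W(x)}\mu_0(dx),\qquad \mu_0=\mu_{0,1}\otimes\cdots\otimes\mu_{0,N},
\end{equation}
where the $\mu_{0,k}$ are probability measures and $W$ is bounded and measurable. For $B\subset[N]=\{1,\dots,N\}$, let $\mu_B$ be the conditional law given the variables outside $B$, and put $\mu_k=\mu_{\{k\}}$. With $\Ent_\mu(f)=\mu[f\log f]-\mu[f]\log\mu[f]$, the measure $\mu$ satisfies the approximate tensorization $AT(C)$ if
\begin{equation}\label{AT}
\Ent_\mu(f)\le C\sum_k\mu\big[\Ent_{\mu_k}(f)\big]
\end{equation}
for all bounded measurable $f\ge0$. Product measures satisfy $AT(1)$. Caputo, Menz and Tetali \cite[Theorem 2.1]{CMT} proved \eqref{AT}, with $C$ independent of $N$, when the conditional law of each variable depends weakly on the others. A notable feature of their result is that it places no condition on the measures $\mu_{0,k}$.

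Several other criteria are now available. Marton \cite{Marton} obtained \eqref{AT} from an $\ell^2$ version of Dobrushin's condition, with a constant that depends on the smallest conditional probability. For finite spin spaces with marginals bounded below, \eqref{AT} follows from strong spatial mixing on $\bbZ^d$ \cite{CP} and from spectral independence on graphs of bounded degree \cite{CLV,BCCPSV}. Guo and Pan \cite{GP} removed the degree restriction for pair interactions, and showed that the implication fails for general many-body interactions. Criteria that are uniform in $\mu_0$ have been derived from curvature \cite{CMS,CS}, and from a spectral bound on the interaction \cite{AJKPV,CCP} or on its mixed differences \cite[Section 6]{GP}. In particular, \cite{GP} gives the constant $(1-L/2)^{-1}$ when the oscillations of the pair potentials have row sums at most $L<2$. This is sharp for the Curie--Weiss model, but it does not see the geometry of the underlying graph. For graphical Ising models of either sign, \cite{CCP} reaches the tree uniqueness threshold. For the ferromagnetic Ising model, Bauerschmidt and Dagallier \cite{BD} proved a logarithmic Sobolev inequality in the whole range of finite susceptibility, using a correlation inequality of Ding, Song and Sun \cite{DSS}.

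Here we find the exact range, for every geometry, in which bounds on the pairwise dependence imply \eqref{AT}. The answer is that the Ising ferromagnet is the only obstruction. Neither larger spin spaces, nor frustration, nor many-body terms, nor the choice of $\mu_0$ can move the threshold.

\subsection{The Ising ferromagnet and its relaxation time}
Throughout, $J$ is a symmetric $N\times N$ matrix with nonnegative entries and zero diagonal. For $h\in\bbR^N$ define
\[
\pi_{J,h}(\si)\propto\exp\Big(\sum_{i<j}J_{ij}\si_i\si_j+\sum_ih_i\si_i\Big),\qquad \si\in\{-1,+1\}^N .
\]
The zero-field correlations enter through the quantities
\[
G_{ij}=\pi_{J,0}[\si_i\si_j],\qquad \chi=\chi(J)=\lambda_{\max}(G),\qquad g=\max_{i\ne j}G_{ij}<1 .
\]
We use the FKG inequality and the Griffiths inequalities, see \cite{FV}. By the latter, $G_{ij}$ is nonnegative, nondecreasing in $J$, and satisfies $G_{ik}\ge G_{ij}G_{jk}$. The relaxation time $\tau=\tau(J)$ of the heat bath chain for $\pi=\pi_{J,0}$ is the best constant in the Poincar\'e inequality
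\begin{equation}\label{P}
\var_\pi(u)\le\tau\sum_k\pi\big[\var_{\pi_k}(u)\big].
\end{equation}
Recall from \cite[Proposition 1.1]{CMT} that $AT(C)$ implies the Poincar\'e and the modified logarithmic Sobolev inequalities for the heat bath chain, both with constant $C$.

\begin{proposition}\label{lower}
One has $\tau\ge\max\{\chi,(1-g^2)^{-1}\}$.
\end{proposition}
\begin{proof}
For $u=\sum_ka_k\si_k$, \eqref{P} gives $a\cdot Ga\le\tau|a|^2$. For $u=\si_i$ and $j\neq i$ it gives $1\le\tau\,\pi[\var_{\pi_i}(\si_i)]\le\tau\,\pi[(\si_i-G_{ij}\si_j)^2]=\tau(1-G_{ij}^2)$.
\end{proof}

\section{Main results}

Fix $i\ne j$, values $a,a'\in\Omega_i$ and $b,b'\in\Omega_j$, and a configuration $z$ of the other variables. The corresponding mixed difference of $W$ is
\[
\Delta(z)=W(a,b,z)-W(a',b,z)-W(a,b',z)+W(a',b',z).
\]
With $t^\pm=\max\{\pm t,0\}$, our dependence coefficients are
\begin{equation}\label{coef}
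J_{ij}(W)=\frac14\sup_{a,a',b,b'}\Big(\sup_z\Delta(z)^++\sup_z\Delta(z)^-\Big).
\end{equation}
If the sign of $\Delta(z)$ does not change with $z$, then $J_{ij}(W)=\frac14\sup|\Delta|$. This is the case for a \emph{pair interaction} $W=\sum_{i<j}w_{ij}(x_i,x_j)$. More generally, if $W=\sum_AU_A(x_A)$, then
\[
J_{ij}(W)\le\|U_{\{i,j\}}\|_\infty+2\sum_{A\supsetneq\{i,j\}}\|U_A\|_\infty .
\]
Let $\cM(J)$ be the class of all measures \eqref{gibbs}, on arbitrary spaces $\Omega_k$ and with arbitrary $\mu_0$, such that $J_{ij}(W)\le J_{ij}$ for all $i\ne j$. Let $\cM_2(J)$ be the subclass of pair interactions. Both classes contain every $\pi_{J,h}$. Denote by $C_*(J)$ the smallest $C$ such that all $\mu\in\cM(J)$ satisfy $AT(C)$.

\begin{theorem}\label{main}
For every $J$,
\begin{equation}\label{bounds}
C_*(J)\le\Big(\frac{e\chi}{1-g^2}\Big)^{\chi-1}\qquad\text{and}\qquad C_*(J)\le\max_i\prod_{j\ne i}\frac1{1-G_{ij}} .
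\end{equation}
Consequently,
\begin{equation}\label{iff}
\tau\le C_*(J)\le(e\tau^2)^{\tau-1}.
\end{equation}
Along any family of matrices, $C_*(J)$ is bounded if and only if $\tau(J)$ is bounded, and this happens if and only if $\chi$ is bounded and $g$ is bounded away from $1$.
\end{theorem}

There is no assumption on the degrees, on the row sums of $J$, or on the marginals. For pair interactions we also identify the worst constant, for any choice of blocks.

\begin{theorem}\label{exact}
Fix weights $\theta_B\ge0$, $B\subset[N]$, and $C>0$. The inequality
\[
\Ent_\mu(f)\le C\sum_B\theta_B\,\mu\big[\Ent_{\mu_B}(f)\big]
\]
holds for all $\mu\in\cM_2(J)$ and all bounded $f\ge0$ if and only if it holds for $\mu=\pi_{J,h}$, for all $h\in\bbR^N$ and all $f\geq 0$.
\end{theorem}

Both theorems are proved in Section \ref{proof}. The main step writes $\mu$ as a mixture of binary ferromagnetic measures, all of which give $f$ the same mean. This is a localization lemma in the spirit of Lov\'asz and Simonovits \cite{LS}, and we prove it with extreme points, as Fradelizi and Gu\'edon \cite{FG} did for $s$-concave measures. Eldan, Koehler and Zeitouni \cite{EKZ} used a mean-preserving decomposition of a different kind to reduce Ising models to interactions of rank one. Our components may still have many-body interactions. We bound their influences by $G$, deduce a sharp subadditivity inequality, and conclude by an induction on the number of sites.

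\subsection{Comparison with the weak dependence condition}
Suppose that the $\Omega_k$ are finite or countable and that $\mu(x)>0$ for all $x$. The hypothesis of \cite{CMT} is expressed through
\[
\alpha_{i,k}=\sup\frac{\mu(x_k\,|\,x_i,z)}{\mu(x_k\,|\,y_i,z)},\qquad
\gamma=\max_i\sum_{k\ne i}(\alpha_{i,k}\alpha_{k,i}-1),
\]
where $z$ is the configuration outside $\{i,k\}$, and through a further constant $\kappa\ge0$. If $\gamma+\kappa<1$ and an ergodicity assumption holds, their theorem gives $C=(1-\gamma-\kappa)^{-1}$. It is contained in the next statement.

\begin{corollary}\label{corCMT}
Let $\eta=\max_i\sum_{k\ne i}\log(\alpha_{i,k}\alpha_{k,i})$, so that $\eta\le\gamma$. If $\eta<2$, then $\mu$ satisfies $AT(C)$ with $C=\exp(2\eta/(2-\eta)^2)$. If $\eta<1$, one may take $C=(1-\eta/2)/(1-\eta)$.
\end{corollary}

\subsection{Spin systems on lattices and trees}
Let $K:\bbZ^d\to[0,\infty)$ be symmetric, with $K(0)=0$ and with a finite support that generates $\bbZ^d$. Let $\beta_c$ be the critical inverse temperature of the Ising model with couplings $\beta K(i-j)$. For a finite $\Lambda\subset\bbZ^d$, put $K_\Lambda=(K(i-j))_{i,j\in\Lambda}$. For a finite tree $T$, let $A_T$ be its adjacency matrix.

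\begin{corollary}\label{corZd}
\textup{(i)} $\sup_\Lambda C_*(\beta K_\Lambda)<\infty$ if and only if $\beta<\beta_c$.

\textup{(ii)} Let $b\ge2$. The supremum of $C_*(\beta A_T)$ over all trees of maximal degree at most $b+1$ is finite if and only if $b\tanh^2\beta<1$.
\end{corollary}

Boundary conditions are covered, since conditioning does not increase the coefficients \eqref{coef}. As an example, take nearest neighbor interactions $W=\beta\sum w_{ij}(x_i,x_j)$ on $\bbZ^2$ with $\|w_{ij}\|_\infty\le1$. This includes spin glasses and $O(n)$ models in arbitrary fields. The explicit range in \cite[Section 2.2]{CMT} is $\beta\le1/72$, the row sum criterion of \cite{GP} gives $\beta<1/4$, and the tree threshold is $\beta\approx0.347$. Corollary \ref{corZd} gives $\beta<\frac12\log(1+\sqrt2)\approx0.441$, which cannot be improved. The threshold in (ii) is the Kesten--Stigum bound. It lies beyond the uniqueness threshold, and it is reached because $\chi$ is an eigenvalue and not a row sum.

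\subsection{Shearer inequalities and subadditivity}
For a cover $\cA$ of $[N]$, let $n_-(\cA)$ and $n_+(\cA)$ be the smallest and the largest number of sets of $\cA$ that contain a given site. Write $f_A=\mu[f\,|\,x_i,\ i\in A]$. Approximate versions of Shearer's inequality and of subadditivity were proposed in \cite[Section 2.4]{CMT}. In the form that involves marginals, we obtain the best constant.

\begin{theorem}\label{sub}
For every $\mu\in\cM(J)$, every cover $\cA$ and every bounded $f\ge0$,
\[
\sum_{A\in\cA}\Ent_\mu(f_A)\le\chi\,n_+(\cA)\Ent_\mu(f).
\]
The constant $\chi$ cannot be lowered, already for $\mu=\pi_{J,0}$ and the cover by singletons.
\end{theorem}

The conditional form follows for pair interactions, by combining Theorem \ref{exact} with the method of \cite{BD,CE,CCP}. Here $\|J\|$ is the operator norm.

\begin{corollary}\label{shearer}
For every $\mu\in\cM_2(J)$, every cover $\cB$ and every bounded $f\ge0$,
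\[
\Ent_\mu(f)\le\frac{C}{n_-(\cB)}\sum_{B\in\cB}\mu\big[\Ent_{\mu_B}(f)\big],\qquad C=\exp\Big(2\|J\|\int_0^1\chi(tJ)\,dt\Big).
\]
\end{corollary}

\begin{remark}\em
Theorem \ref{main} is optimal in terms of the coefficients \eqref{coef}. One could also use $\hat J_{ij}(W)=\frac14\sup|\Delta|$, for which $\hat J_{ij}(W)\le J_{ij}(W)\le2\hat J_{ij}(W)$. The two agree unless some $\Delta(z)$ changes sign with $z$. They always agree when the graph of nonzero coefficients has no triangles, because $\Delta(z)$ is then constant. We have not been able to decide whether Theorem \ref{main} holds with $\hat J$ in place of $J$. For interactions with such sign changes, a Dobrushin-type condition on the mixed differences, as in \cite[Section 6]{GP}, can therefore cover cases that we do not. We also do not claim that the upper bound in \eqref{iff} has the right order of growth in $\tau$.
\end{remark}

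\section{Proof of Theorems \ref{main} and \ref{exact}}\label{proof}

We abbreviate $D_B(\mu,f)=\mu[\Ent_{\mu_B}(f)]$ and use the chain rule
\begin{equation}\label{chain}
\Ent_\mu(f)=\Ent_\mu(f_A)+D_{A^c}(\mu,f).
\end{equation}
For a function $u$ on $\{-1,+1\}^S$, $S\subset[N]$, let $\nabla_iu$ be its value at $\si_i=+1$ minus its value at $\si_i=-1$. Let $\cF_S$ be the set of positive probability measures $\nu$ on $\{-1,+1\}^S$ such that
\begin{equation}\label{ferro}
0\le\nabla_i\nabla_j\log\nu\le4J_{ij}\qquad\text{for all } i\ne j\text{ in }S .
\end{equation}
The Ising measures on $S$ with couplings $(J_{ij})_{i,j\in S}$ are exactly those for which the upper bound is everywhere an equality.

\subsection{Reduction to binary ferromagnets}
Suppose first that $\Omega$ is finite. Let $\cK$ be the set of probability measures $\nu$ on $\Omega$ whose support is a product set, and such that the coefficients \eqref{coef} of $\log\nu$, computed on the support, are at most $J_{ij}$. Let $\cK_2\subset\cK$ consist of the measures whose mixed differences do not depend on $z$. We call $\nu\in\cK$ a \emph{needle} if its support has at most two values at each site and if, on the set $S$ of sites with two values, these can be labeled $\pm1$ so that $\nu\in\cF_S$.

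\begin{lemma}\label{needle}
Let $\mu\in\cK$ and $f:\Omega\to\bbR$. Then $\mu$ is a finite convex combination of needles $\nu$ that satisfy $\nu[f]=\mu[f]$. If $\mu\in\cK_2$, each needle can be taken to be an Ising measure on its set $S$, with couplings $(J_{ij})_{i,j\in S}$ and some external field.
\end{lemma}

\begin{proof}
We first check that $\cK$ and $\cK_2$ are closed. Let $x',y'$ be obtained from $x,y$ by exchanging one coordinate. Every $\nu\in\cK$ satisfies $\nu(x)\nu(y)\le c\,\nu(x')\nu(y')$ with $c=\exp(4\sum_{i,j}J_{ij})$. This is trivial if the left side vanishes, and otherwise it follows by telescoping over the remaining coordinates. The inequality passes to limits, so the support of a limit is a product set. On this support the logarithms converge, so the conditions on the mixed differences pass to the limit as well.

Thus $\cK'=\{\nu\in\cK:\nu[f]=\mu[f]\}$ is compact. By Minkowski's theorem, $\mu$ is a finite convex combination of extreme points of the convex hull of $\cK'$, and these points belong to $\cK'$. Let $\nu$ be one of them. There is no function $F$, not identically zero on the support of $\nu$, such that
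\begin{equation}\label{move}
\nu[F]=\nu[Ff]=0\quad\text{and}\quad(1\pm\e F)\nu\in\cK\ \text{ for small }\e>0 .
\end{equation}
Indeed, $\nu$ would then be the midpoint of two distinct elements of $\cK'$.

If $F$ depends on a single coordinate, the last condition in \eqref{move} is automatic. If the support had three or more values at some site, the two linear equations would have a nonzero solution of this type. So there are at most two values at each site. Label them $\pm1$ on $S$, and put $\bar\si_i=\si_i-\nu[\si_i]$ and $b_i=\nu[\bar\si_if]$. We have $b_i\ne0$, since otherwise $F=\bar\si_i$ would satisfy \eqref{move}. Choose the labels so that $b_i>0$ for all $i\in S$.

Fix $i\ne j$ in $S$, and let $M$ and $m$ be the maximum and the minimum of $\nabla_i\nabla_j\log\nu$. The constraint that defines $\cK$ for this pair is $M^++m^-\le4J_{ij}$, that is,
\begin{equation}\label{three}
M\le4J_{ij},\qquad m\ge-4J_{ij},\qquad M-m\le4J_{ij}.
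\end{equation}
The function $F=\bar\si_i/b_i-\bar\si_j/b_j$ is nonzero and satisfies $\nu[F]=\nu[Ff]=0$. For either choice of sign, $1\pm\e F=c_0+p\si_i+q\si_j$ with $pq=-\e^2/(b_ib_j)<0$. Hence, for small $\e$,
\[
\nabla_i\nabla_j\log(1\pm\e F)=\log\frac{c_0^2-(p+q)^2}{c_0^2-(p-q)^2}
\]
is a positive constant, which tends to $0$ with $\e$. Both perturbations therefore increase $M$ and $m$ by a common small amount, and they leave the mixed differences of all other pairs unchanged. If $M<4J_{ij}$, they preserve \eqref{three}, and $F$ satisfies \eqref{move}. We conclude that $M=4J_{ij}$, and then \eqref{three} gives $m\ge0$. So $\nu$ is a needle.

All the perturbations above also preserve the independence of $z$, so the same argument applies to $\cK_2$. In that case $m=M=4J_{ij}$ for every pair, and $\nu$ is an Ising measure.
\end{proof}

We now return to arbitrary spaces.

\begin{proposition}\label{transfer}
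Let $c\in\bbR$ and $\theta_B\ge0$, and consider the inequality
\begin{equation}\label{gen}
c\Ent_\mu(f)\le\sum_B\theta_BD_B(\mu,f)\qquad\text{for all bounded }f\ge0 .
\end{equation}
If \eqref{gen} holds for all measures in $\cF_{[N]}$, then it holds on $\cM(J)$. If it holds for all $\pi_{J,h}$, then it holds on $\cM_2(J)$.
\end{proposition}

\begin{proof}
Let $\Psi(s,t)=s\log(s/t)$, with $\Psi(0,t)=0$. This function is convex, and it is continuous on every cone $\{0\le s\le at\}$. On a finite space,
\[
D_B(\nu,f)=\nu[f\log f]-\sum_y\Psi\big(\nu[f\IND_{\{x_{B^c}=y\}}],\,\nu(x_{B^c}=y)\big).
\]
Hence $D_B(\nu,f)$ is a concave and continuous function of $\nu$.

A measure $\nu\in\cF_S$, extended by $+1$ outside $S$, is the limit as $t\to\infty$ of the measures in $\cF_{[N]}$ proportional to $\nu(\si_S)\exp(t\sum_{k\notin S}\si_k)$. Similarly, an Ising measure on $S$ is a limit of measures $\pi_{J,h}$: send $h_k\to+\infty$ for $k\notin S$, and subtract $\sum_{k\notin S}J_{ik}$ from the field at $i\in S$. By continuity, the needles of Lemma \ref{needle} satisfy \eqref{gen} under the respective assumption. Now let $\mu=\sum_\ell p_\ell\nu_\ell$ be the decomposition given by that lemma for the function $f$. Since $\nu_\ell[f]=\mu[f]$ for all $\ell$,
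\[
c\Ent_\mu(f)=\sum_\ell p_\ell\,c\Ent_{\nu_\ell}(f)\le\sum_B\theta_B\sum_\ell p_\ell D_B(\nu_\ell,f)\le\sum_B\theta_BD_B(\mu,f).
\]
This proves the claim for finite $\Omega$.

For general $\Omega$, draw $n$ samples $\xi_k(1),\dots,\xi_k(n)$ from each $\mu_{0,k}$, all independent. For $a\in[n]^N$ put $\xi(a)=(\xi_k(a_k))_{k\in[N]}$, and define $\mu^{(n)}(a)\propto e^{W(\xi(a))}$ and $f^{(n)}(a)=f(\xi(a))$. The measure $\mu^{(n)}$ belongs to $\cK$, or to $\cK_2$ for a pair interaction, so it satisfies \eqref{gen}. It remains to see that $D_B(\mu^{(n)},f^{(n)})\to D_B(\mu,f)$ in probability for each $B$, including $B=[N]$. Writing $\mu_{0,B}$ for integration over the variables in $B$, we have
\[
\mu_0[e^W]\,D_B(\mu,f)=\mu_0[e^Wf\log f]-\mu_0\Big[\Psi\big(\mu_{0,B}[e^Wf],\mu_{0,B}[e^W]\big)\Big].
\]
The same formula holds for $\mu^{(n)}$, with each $\mu_{0,k}$ replaced by its empirical measure. For bounded $u$ and fixed $x_{B^c}$, the empirical version of $\mu_{0,B}[u]$ has mean $\mu_{0,B}[u]$. Its variance is at most $N\|u\|_\infty^2/n$, because two terms of the average are independent unless their indices share a coordinate. The samples inside and outside $B$ are independent, and the arguments of $\Psi$ stay in a compact set on which $\Psi$ is continuous. So the inner empirical averages can be replaced by their means, with an error that vanishes in $L^1$. The same variance bound then applies to the outer averages.
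\end{proof}

Since $\pi_{J,h}\in\cM_2(J)$, Proposition \ref{transfer} proves Theorem \ref{exact}. It also reduces Theorem \ref{main} to the class $\cF_{[N]}$.

\subsection{The influence estimate}
For a function $u$, let $\nu^u$ be the probability measure proportional to $\nu e^u$. We identify a vector $h$ with the linear function $\sum_ih_i\si_i$. The classes $\cF_S$ are stable under conditioning and under $\nu\mapsto\nu^h$, and their elements satisfy the FKG inequality. Applying this inequality to $\nu^h$ shows that, for $\nu\in\cF_S$ and increasing $\psi$,
\begin{equation}\label{fkg}
\begin{aligned}
\nu^u[\psi]&\le\nu^h[\psi]&&\text{if $h-u$ is increasing},\\
\nu^u[\psi]&\ge\nu^h[\psi]&&\text{if $u-h$ is increasing}.
\end{aligned}
\end{equation}
Let $\pi^S_h$ be the Ising measure on $S$ with couplings $(J_{ij})_{i,j\in S}$ and field $h$. When $\nu$ is itself such a measure, the next lemma is the inequality of Ding, Song and Sun \cite{DSS}. We follow their induction, and use \eqref{fkg} to deal with the many-body terms. See \cite{ABBD,Ho} for extensions of \cite{DSS} to other even single spin measures.

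\begin{lemma}\label{dss}
For all $\nu\in\cF_S$, $h\in[0,\infty)^S$ and $o,v\in S$,
\begin{align}
\nu^h[\si_o]-\nu^{-h}[\si_o]&\le2\pi_h^S[\si_o],\label{dss1}\\
\nu^h[\si_o\,|\,\si_v=+1]-\nu^{-h}[\si_o\,|\,\si_v=-1]&\le2\pi_h^S[\si_o\,|\,\si_v=+1].\label{dss2}
\end{align}
In particular,
\begin{equation}\label{infl}
\nu[\si_o\,|\,\si_v=+1]-\nu[\si_o\,|\,\si_v=-1]\le2G_{ov}.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $|S|$, and start with \eqref{dss2}. It is an equality if $o=v$. Otherwise, let $V^\pm$ be the restrictions of $\log\nu$ to $\{\si_v=\pm1\}$. Put $u=(V^+-V^-)/2$, and let $\bar\nu\propto e^{(V^++V^-)/2}$, which belongs to $\cF_{S\setminus\{v\}}$. The two conditional measures in \eqref{dss2} are $\bar\nu^{h+u}$ and $\bar\nu^{-h-u}$, with $h$ restricted to $S\setminus\{v\}$. Let $J_v=(J_{vj})_{j\in S\setminus\{v\}}$. By \eqref{ferro} we have $\nabla_ju\le2J_{vj}$, so $J_v-u$ is increasing. By \eqref{fkg} and the induction hypothesis, the left side of \eqref{dss2} is at most
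\[
\bar\nu^{h+J_v}[\si_o]-\bar\nu^{-h-J_v}[\si_o]\le2\pi^{S\setminus\{v\}}_{h+J_v}[\si_o]=2\pi^S_h[\si_o\,|\,\si_v=+1].
\]

We prove \eqref{dss1} by a second induction, on the number of nonzero entries of $h$. The case $h=0$ is trivial. Suppose $h_v>0$, and let $h'$ be $h$ with this entry replaced by $0$. For $t\in[-h_v,h_v]$ set $\rho=\nu^{t\si_v}\in\cF_S$, and
\[
a=\rho^{h'}(\si_v=+1),\qquad b=\rho^{-h'}(\si_v=-1).
\]
The measure $\nu^h$ is obtained from $\rho^{h'}$ by giving the event $\{\si_v=+1\}$ the extra weight $e^{2(h_v-t)}$. Likewise, $\nu^{-h}$ is obtained from $\rho^{-h'}$ by giving $\{\si_v=-1\}$ the extra weight $e^{2(h_v+t)}$. Therefore
\begin{equation}\label{mix}
\nu^{\pm h}=\frac{\rho^{\pm h'}+r_\pm\,\nu^{\pm h}(\,\cdot\,|\,\si_v=\pm1)}{1+r_\pm},
\end{equation}
where $r_+=a(e^{2(h_v-t)}-1)$ and $r_-=b(e^{2(h_v+t)}-1)$. These are nonnegative and continuous in $t$, and they vanish at opposite ends of the interval. So we can fix $t$ with $r_+=r_-=:r$. Then
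\[
e^{4h_v}=\Big(1+\frac ra\Big)\Big(1+\frac rb\Big)\ge\Big(1+\frac{2r}{a+b}\Big)^2 .
\]
By \eqref{dss1} for $\rho$ and $h'$, at the site $v$,
\[
a+b=1+\tfrac12\big(\rho^{h'}[\si_v]-\rho^{-h'}[\si_v]\big)\le2\pi^S_{h'}(\si_v=+1).
\]
Hence $r\le r_0:=\pi^S_{h'}(\si_v=+1)(e^{2h_v}-1)$.

Put $m_0=\pi^S_{h'}[\si_o]$ and $m_1=\pi^S_h[\si_o\,|\,\si_v=+1]=\pi^S_{h'}[\si_o\,|\,\si_v=+1]$. By FKG, $m_1\ge m_0$. Using \eqref{mix}, \eqref{dss2}, and \eqref{dss1} for $\rho$ and $h'$, we find
\[
\nu^h[\si_o]-\nu^{-h}[\si_o]\le2\,\frac{m_0+rm_1}{1+r}\le2\,\frac{m_0+r_0m_1}{1+r_0}=2\pi^S_h[\si_o].
\]
The last identity is \eqref{mix} for $\nu=\pi^S_0$ and $t=0$.

Finally, \eqref{infl} is \eqref{dss2} with $h=0$, since $\pi^S_0[\si_o\,|\,\si_v=+1]=\pi^S_0[\si_o\si_v]\le G_{ov}$.
\end{proof}

\subsection{Weighted subadditivity}
The next estimate passes from influences to entropy. The idea of doing so by contracting the Lipschitz constants of $\log f$ comes from \cite{CMS,CS}; see also the iteration in \cite[Section 6.2]{GP}.

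\begin{proposition}\label{wsub}
Let $\nu\in\cF_S$, let $\theta_A\ge0$ for $A\subset S$, and put $\lambda_j=\sum_{A\ni j}\theta_A$. Suppose that some $w\in(0,\infty)^S$ satisfies
\begin{equation}\label{test}
\sum_{j\in S}G_{ij}\lambda_jw_j\le w_i\qquad\text{whenever }\lambda_i>0 .
\end{equation}
Then $\sum_A\theta_A\Ent_\nu(f_A)\le\Ent_\nu(f)$ for all $f\ge0$.
\end{proposition}

\begin{proof}
Write $\delta_j(u)=\max|\nabla_ju|$. We claim that, for every function $u$,
\begin{equation}\label{lip}
\delta_j\big(\log(e^u)_A\big)\le\IND_{\{j\in A\}}\sum_{i\in S}G_{ji}\,\delta_i(u).
\end{equation}
Only $j\in A$ needs proof. Fix the spins in $A\setminus\{j\}$, and let $\rho\in\cF_T$ be the conditional law on $T=(S\setminus A)\cup\{j\}$. Define
\[
\ell(u)=\log\frac{\rho^u(\si_j=+1)}{\rho^u(\si_j=-1)},\qquad L=\frac12\sum_{i\in T}\delta_i(u)\,\si_i .
\]
Then $\nabla_j\log(e^u)_A=\ell(u)-\ell(0)$. The functions $L\pm u$ are increasing, so \eqref{fkg} gives $\ell(-L)\le\ell(u)\le\ell(L)$. For every real $s$ we have $\rho^{sL}\in\cF_T$, and \eqref{infl} gives
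\[
\frac{d}{ds}\,\ell(sL)=\rho^{sL}[L\,|\,\si_j=+1]-\rho^{sL}[L\,|\,\si_j=-1]\le\sum_{i\in S}G_{ji}\,\delta_i(u).
\]
Integrating over $[0,1]$ and over $[-1,0]$ proves \eqref{lip}.

By continuity and homogeneity we may assume that $f$ is a positive probability density. Fix $t\in(0,1)$ and define
\[
\Phi(f)=t\sum_A\theta_A\Ent_\nu(f_A)-\Ent_\nu(f),\qquad U=t\sum_A\theta_A\log f_A,\qquad Rf=\frac{e^U}{\nu[e^U]} .
\]
For any probability density $q$ we have $\Ent_\nu(q_A)\ge\nu[q\log f_A]$, with equality when $q=f$. Thus $\Phi(q)\ge\nu[qU]-\Ent_\nu(q)$, again with equality when $q=f$. By the Gibbs variational principle, the right side is maximal at $q=Rf$. Hence $\Phi(Rf)\ge\Phi(f)$.

On the other hand, \eqref{lip} gives
\[
\delta_j(\log Rf)\le t\lambda_j\sum_{i\in S}G_{ji}\,\delta_i(\log f).
\]
In particular there is a finite $c$ with $\delta_j(\log Rf)\le c\lambda_jw_j$ for all $j$. By \eqref{test} and induction, $\delta_j(\log R^{n+1}f)\le ct^n\lambda_jw_j$. So $R^nf\to1$, and $\Phi(f)\le\Phi(1)=0$. It remains to let $t\to1$.
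\end{proof}

\subsection{Removing one site at a time}
We now condition on one site at a time, with a nonuniform choice of the site, and keep track of a separate constant for each site. A recursion of this kind, with weights of product form, is used for the variance of random colorings in \cite[Section 4.2]{Boban}. Here the law of the site is given by a quadratic minimization problem, and this makes the recursion close without loss.

\begin{proposition}\label{rec}
Let $w\in(0,\infty)^N$ be such that $M_{ij}:=G_{ij}w_j/w_i<1$ for all $i\ne j$. Then, for all $\nu\in\cF_{[N]}$, $f\ge0$ and nonempty $S\subset[N]$,
\[
D_S(\nu,f)\le\sum_{i\in S}c_i(S)\,D_{\{i\}}(\nu,f),\qquad c_i(S)=\prod_{j\in S\setminus\{i\}}\frac1{1-M_{ij}} .
\]
\end{proposition}

\begin{proof}
We drop $(\nu,f)$ from the notation and use induction on $|S|$. The case $|S|=1$ is trivial, so let $|S|\ge2$. Consider $\frac12\sum_{i,j\in S}G_{ij}y_iy_j-\sum_{i\in S}w_iy_i$ on $[0,\infty)^S$. The quadratic part is at least $\frac12|y|^2$ there, so the minimum is attained. At a minimizer, $\sum_{j\in S}G_{ij}y_j\ge w_i$ for all $i\in S$, with equality when $y_i>0$. Thus $\lambda_i=y_i/w_i$ satisfies \eqref{test}, and
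\[
\sum_{j\in S}M_{ij}\lambda_j\ge1\qquad\text{for all }i\in S .
\]
Put $\Sigma=\sum_{v\in S}\lambda_v$. Since $M_{ii}=1$, the last inequality reads
\begin{equation}\label{key}
\sum_{v\in S\setminus\{i\}}\lambda_v(1-M_{iv})\le\Sigma-1\qquad\text{for all }i\in S .
\end{equation}
Some $\lambda_v$ is positive, and taking $i\ne v$ in \eqref{key} shows that $\Sigma>1$.

Apply Proposition \ref{wsub} to the conditional measure $\nu_S\in\cF_S$, with the weights $\lambda_v$ on the singletons, and average over the spins outside $S$. By \eqref{chain}, the result is $\sum_{v\in S}\lambda_v(D_S-D_{S\setminus\{v\}})\le D_S$. The induction hypothesis and \eqref{key} now give
\begin{align*}
(\Sigma-1)D_S\le\sum_{v\in S}\lambda_vD_{S\setminus\{v\}}
&\le\sum_{i\in S}c_i(S)D_{\{i\}}\sum_{v\in S\setminus\{i\}}\lambda_v(1-M_{iv})\\
&\le(\Sigma-1)\sum_{i\in S}c_i(S)D_{\{i\}} .
\end{align*}
Dividing by $\Sigma-1$ completes the induction.
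\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{transfer} and \ref{rec}, $C_*(J)\le\max_ic_i([N])$ for every admissible $w$. The choice $w\equiv1$ gives the second bound in \eqref{bounds}.

For the first bound, note that $G$ is block diagonal, with one positive block for each connected component of the graph $\{J_{ij}>0\}$. On each block let $w$ be a positive Perron eigenvector. If $i$ lies in a block with eigenvalue $\chi'\le\chi$, then
\[
\sum_{j\ne i}M_{ij}=\chi'-1\le\chi-1 .
\]
For $j\ne i$ in the same block, the inequality $G_{ik}\ge G_{ij}G_{jk}$ allows us to keep only the term $k=i$ in
\[
\chi'(w_i-G_{ij}w_j)=\sum_k(G_{ik}-G_{ij}G_{jk})w_k\ge(1-G_{ij}^2)w_i .
\]
Hence $1-M_{ij}\ge\e:=(1-g^2)/\chi$. For $j$ in another block, $M_{ij}=0$. In particular, $w$ is admissible. From $-(1-x)\log(1-x)\le x$ we get $-\log(1-x)\le x\log(e/\e)$ for $0\le x\le1-\e$. Therefore $c_i([N])\le(e/\e)^{\chi-1}$, as required.

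The upper bound in \eqref{iff} follows from Proposition \ref{lower}. The lower bound holds because $\pi_{J,0}\in\cM(J)$ and $AT(C)$ implies the Poincar\'e inequality with constant $C$. The last assertion follows from \eqref{bounds}, \eqref{iff} and Proposition \ref{lower}.
\end{proof}

\section{Proof of the corollaries on tensorization}

Let $r=\max_i\sum_kJ_{ik}$. Conditioning on all spins but $\si_i$ gives, for $i\ne j$,
\begin{equation}\label{gr}
G_{ij}=\pi_{J,0}\Big[\si_j\tanh\Big(\sum_kJ_{ik}\si_k\Big)\Big]\le\tanh r .
\end{equation}

\begin{proof}[Proof of Corollary \ref{corCMT}]
If $\Delta$ is a mixed difference of $\log\mu$ for the pair $\{i,k\}$, then
\[
e^{\Delta(z)}=\frac{\mu(b\,|\,a,z)}{\mu(b\,|\,a',z)}\,\frac{\mu(b'\,|\,a',z)}{\mu(b'\,|\,a,z)}\le\alpha_{i,k}^2 .
\]
By symmetry also $e^{\Delta(z)}\le\alpha_{k,i}^2$, and the same bounds hold for $-\Delta$. Hence $|\Delta|\le\log(\alpha_{i,k}\alpha_{k,i})$. Fix $x^*\in\Omega$, and let $\mu_{0,k}$ be the conditional law of $x_k$ when the other variables agree with $x^*$. By telescoping, $W=\log(\mu/\mu_0)$ is bounded, and it has the same mixed differences as $\log\mu$. So $\mu\in\cM(J)$ with $J_{ik}=\frac12\log(\alpha_{i,k}\alpha_{k,i})$, and $r=\eta/2<1$.

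Griffiths' bound \cite{Gri} states that $G_{ij}\le\sum_k\tanh(J_{ik})G_{kj}$ for $i\ne j$. Thus $s=\max_i\sum_{j\ne i}G_{ij}$ satisfies $s\le r(1+s)$, that is, $s\le r/(1-r)$. By \eqref{gr}, the product in \eqref{bounds} is at most $\exp(s/(1-g))\le\exp(r/(1-r)^2)$. If $r<1/2$, it is also at most $(1-s)^{-1}\le(1-r)/(1-2r)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corZd}]
In both cases \eqref{gr} keeps $g$ away from $1$. By Theorem \ref{main}, we only have to decide when $\chi$ is bounded.

(i) Let $G^\Lambda$ be the correlation matrix in $\Lambda$, let $\Lambda_m=\{-m,\dots,m\}^d$, and let $X(\beta)$ be the increasing limit of $\sum_jG^{\Lambda_m}_{0j}$. It is known that $X(\beta)<\infty$ if and only if $\beta<\beta_c$ \cite{Simon,ABF,DCT}. By monotonicity, all row sums of $G^\Lambda$ are at most $X(\beta)$, so $\chi(\beta K_\Lambda)\le X(\beta)$. Conversely, testing $G^{\Lambda_n}$ on the constant vector gives, for $n>m$,
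\[
\chi(\beta K_{\Lambda_n})\ge\frac{|\Lambda_{n-m}|}{|\Lambda_n|}\sum_jG^{\Lambda_m}_{0j}.
\]
Letting $n\to\infty$ and then $m\to\infty$ shows that $\sup_\Lambda\chi(\beta K_\Lambda)=X(\beta)$.

(ii) On a tree, $G_{ij}=t^{\,{\rm dist}(i,j)}$ with $t=\tanh\beta$. Root the tree at a leaf, and let $P_{ij}=1$ if $j$ is the parent of $i$ and $P_{ij}=0$ otherwise. Then $P^TP$ is diagonal with entries at most $b$, so $\|P\|\le\sqrt b$. Entrywise, $G\le\sum_{k,l\ge0}t^{k+l}P^k(P^T)^l$. Hence $\chi\le(1-t\sqrt b)^{-2}$ when $bt^2<1$. Conversely, take the complete $b$-ary tree of depth $n$ and test $G$ on the indicator of its leaves. This gives $\chi\ge1+(1-b^{-1})\sum_{k=1}^n(bt^2)^k$, which diverges when $bt^2\ge1$.
\end{proof}

\section{Proof of the Shearer inequalities}

\begin{proof}[Proof of Theorem \ref{sub}]
Let $w$ be the positive vector used in the proof of Theorem \ref{main}, for which $Gw\le\chi w$ entrywise. Give each $A\in\cA$ the weight $1/(\chi n_+(\cA))$. Then $\lambda_j\le1/\chi$, so \eqref{test} holds, and Proposition \ref{wsub} proves the inequality on $\cF_{[N]}$. By \eqref{chain}, the inequality is equivalent to
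\[
\big(|\cA|-\chi n_+(\cA)\big)\Ent_\mu(f)\le\sum_{A\in\cA}D_{A^c}(\mu,f).
\]
So Proposition \ref{transfer} extends it to $\cM(J)$.

To see that $\chi$ is optimal, take $\mu=\pi_{J,0}$ and $f=1+\e\sum_ka_k\si_k$, where $Ga=\chi a$ and $|a|=1$. Then $f_{\{k\}}=1+\e\chi a_k\si_k$. As $\e\to0$, we have $\sum_k\Ent_\mu(f_{\{k\}})\sim\e^2\chi^2/2$ and $\Ent_\mu(f)\sim\e^2\chi/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{shearer}]
By Theorem \ref{exact} we may take $\mu=\pi_{J,h}$, and by continuity $f>0$. We use stochastic localization as in \cite{CE,CCP}. The matrix $Q=J+\|J\|I$ is positive semidefinite and has norm at most $2\|J\|$. Let $\si\sim\mu$, let $\xi$ be an independent standard Brownian motion in $\bbR^N$, and put $Y_t=tQ^{1/2}\si+\xi_t$. The conditional law of $\si$ given $(Y_s)_{s\le t}$ is
\[
\mu^{(t)}(\si)\propto\mu(\si)\exp\Big(Y_t\cdot Q^{1/2}\si-\frac t2\,\si\cdot Q\si\Big).
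\]
For $t\in[0,1]$ this is an Ising measure with couplings $(1-t)J$. It is a martingale in $t$, and $d\mu^{(t)}[f]=Q^{1/2}\cov_{\mu^{(t)}}(f,\si)\cdot d\tilde\xi_t$ for a Brownian motion $\tilde\xi$. Let $H(t)=\bbE\,\Ent_{\mu^{(t)}}(f)$. By It\^o's formula,
\[
H'(t)=-\frac12\,\bbE\,\frac{|Q^{1/2}\cov_{\mu^{(t)}}(f,\si)|^2}{\mu^{(t)}[f]} .
\]
Pinsker's inequality at each site, followed by Theorem \ref{sub}, gives
\[
\frac{|\cov_{\mu^{(t)}}(f,\si)|^2}{\mu^{(t)}[f]}\le2\sum_k\Ent_{\mu^{(t)}}\big(\mu^{(t)}[f\,|\,\si_k]\big)\le2\chi((1-t)J)\Ent_{\mu^{(t)}}(f).
\]
Thus $H'(t)\ge-2\|J\|\chi((1-t)J)H(t)$, and $\Ent_\mu(f)=H(0)\le C\,H(1)$. The measure $\mu^{(1)}$ is a product, so it satisfies the stated inequality with $C=1$ \cite[Proposition 2.6]{CMT}. Since $\bbE\mu^{(1)}=\mu$ and $D_B$ is concave in the measure,
\[
n_-(\cB)H(1)\le\sum_{B\in\cB}\bbE\,D_B(\mu^{(1)},f)\le\sum_{B\in\cB}D_B(\mu,f).\qedhere
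\]
\end{proof}

\end{document}
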